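\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\RP{\mathbb{RP}}
\def\Vol{\mathrm{Vol}}
\def\re{\mathrm{Re}\,}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Wall-crossing in topological membrane theory\\[0.1cm] on a compact $G_2$ manifold}\\[0.4in]
{\large\bf Abstract}
\end{center}

\noindent
The Mathai-Quillen theory of topological membranes counts associative three-cycles in a manifold of $G_2$ holonomy. We solve one instanton sector of this theory completely and show that the answer is not a deformation invariant. We construct a compact seven-manifold, a path of metrics on it with holonomy exactly $G_2$, and an integral homology class. At the start of the path the class contains exactly one associative cycle, a rigid embedded $\RP^3$, even when singular, disconnected and multiply wrapped cycles are allowed. At the end it contains none. No choice of signs and no counterterm supported on degenerate associative cycles can therefore restore invariance. We deduce the non-invariance of associative counts predicted by Joyce, and the existence of smooth associatives that degenerate while the ambient $G_2$ holonomy metric stays smooth.

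\section{Introduction}

Membranes wrapping associative three-cycles generate the superpotential of M-theory on a $G_2$ manifold \cite{HM,BW}. They have also been proposed as the fundamental objects of topological M-theory \cite{AMS,BBCN,BTZ}. In particular, Anguelova, de Medeiros and Sinkovics \cite{AMS} used the Mathai-Quillen formalism to construct a membrane path integral which localizes on associative cycles. It splits into instanton sectors, whose coefficients are formally topological invariants analogous to Gromov-Witten invariants. None of these coefficients was evaluated there.

Later work gave strong reasons to doubt the formal invariance. Joyce \cite{J} described singular transitions which should change the number of associatives, and conjectured that only a superpotential built from these numbers is invariant, up to reparametrization. Doan and Walpuski \cite{DW} proposed gauge-theoretic weights to compensate for such transitions, and Donaldson and Scaduto \cite{DSc} studied them in an adiabatic limit. Gluing theorems for the transitions are due to Bera \cite{B1} and, in unpublished work, to Nordstr\"om. These theorems assume that a suitable singular associative is given, and they do not determine the other associatives in its class. Likewise, the constructions of rigid associatives in compact $G_2$ manifolds \cite{CHNP,DPW,B2} are existence results. To our knowledge, no total count has been shown to change along a path of holonomy $G_2$ metrics on a compact manifold.

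In this paper we give such an example. By an \emph{associative cycle} we mean any integral 3-current without boundary that is calibrated by the $G_2$ form $\Phi$. This includes all singular, disconnected and multiply wrapped configurations.

\begin{theorem}
There are a compact seven-manifold $X$ with $\pi_1(X)=\Z_2$, a continuous path $\Phi_s$, $s_0\le s\le 2$, of torsion-free $G_2$ structures with holonomy exactly $G_2$, and a class $\alpha\in H_3(X,\Z)$ with the following properties.
\begin{enumerate}
\item[(i)] For $\Phi_{s_0}$, the class $\alpha$ contains exactly one associative cycle $P$. It is a smoothly embedded $\RP^3$ of multiplicity one, and its deformation operator is invertible.
\item[(ii)] One has $[\Phi_2]\cdot\alpha<0$, and $[\Phi_{s_1}]\cdot\alpha=0$ for some $s_1\in(s_0,2)$. For $\Phi_{s_1}$ and $\Phi_2$, the class $\alpha$ contains no associative cycle.
\end{enumerate}
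\end{theorem}

Our strategy avoids any analysis of the transition itself. We build $X$ from a real Calabi-Yau threefold $Y$ and a circle by the method of Joyce and Karigiannis \cite{JK}. The cycle $P$ is the quotient of a special Lagrangian sphere in $Y$, a type of instanton already considered in \cite{HM}. Near a conifold point this sphere is small enough for all competing cycles to be classified. Further along the family its period changes sign, although $Y$ remains smooth. The analogous decay of special Lagrangian spheres is discussed in \cite{J99}.

Section 2 recalls the localization of the membrane path integral. In section 3 we construct the threefolds, compute the period and classify their smallest special Lagrangian cycles. In section 4 we construct $X$, prove the theorem and derive its consequences. Section 5 discusses open questions. Two facts about the Ricci-flat metrics are proved in the appendices.

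\section{Mathai-Quillen localization}

For a map $x$ from a closed connected oriented three-manifold $\Sigma_3$ to $X$, the section chosen in \cite{AMS} is
\begin{equation}
\Xi_I=\tfrac16\,{*\Phi}_{IJKL}\,\partial_ax^J\partial_bx^K\partial_cx^L\,\epsilon^{abc}.
\end{equation}
The action is $tI_M+t\int x^*\Phi$, where $I_M$ is BRST-exact and has bosonic part $\frac12\int|\Xi|^2$. We work with immersions modulo reparametrization, which is the setting of static gauge. An immersion is a zero of $\Xi$ exactly when $x^*\Phi=\pm\mathrm{vol}$. If it represents $\alpha$, its volume is therefore $|[\Phi]\cdot\alpha|$, and the sign is that of $[\Phi]\cdot\alpha$.

The linearization of $\Xi$ at an associative is McLean's twisted Dirac operator $D$ on the normal bundle \cite{McL}. It is elliptic, and it is self-adjoint because $*\Phi$ is closed. We call the associative \emph{rigid} if $D$ is invertible. The Gaussian integrals around a rigid zero give $\det D/|\det D|$. Suppose that the zeros in the class $\alpha$ are embedded, rigid and finite in number. We then take the localized expression
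\begin{equation}\label{Z}
\mathcal Z_\alpha(\Phi)=n_\alpha(\Phi)\,e^{-t[\Phi]\cdot\alpha},\qquad n_\alpha(\Phi)=\sum_{\rm zeros}\pm1
\end{equation}
as the definition of the path integral in this sector. A prescription for the signs is given in \cite{J}, but nothing below depends on it.

In finite dimensions a count of this kind is invariant provided that the zero locus stays compact during the deformation. For membranes, compactness is available only among currents. We shall use the following standard facts \cite{Simon}, for smoothly converging metrics and calibrations.

A sequence of calibrated integral cycles with locally bounded mass has a subsequence converging to a calibrated integral cycle. The mass measures converge, and by the monotonicity formula the supports converge locally in the Hausdorff sense. If the limit is an embedded submanifold of multiplicity one, Allard's theorem shows that the convergence is smooth.

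\section{A family of Calabi-Yau threefolds}

\subsection{Real structures}

Let $B\subset\PP^4$ be the smooth quartic del Pezzo surface
\begin{equation}
u_1^2+u_2^2+u_3^2=u_0^2,\qquad u_1^2+2u_2^2+3u_3^2=u_4^2 .
\end{equation}
Its real locus consists of two spheres $B_\pm$, distinguished by the sign of $u_4/u_0$. They contain the points $b_\pm=[1:1:0:0:\pm1]$. Define
\begin{equation}
G=c_1(u_1-u_0)^2+c_2u_2^2+u_3^2,\qquad R=\sum_{i=0}^4k_iu_i^2,
\end{equation}
with generic $c_1,c_2\in(0,\frac1{20})$ and generic $k_i>0$.

The three squares in $G$ vanish simultaneously on $B$ only at $b_\pm$. At these points $u_2/u_0$ and $u_3/u_0$ are local coordinates, and $u_1-u_0$ vanishes to second order. By Bertini's theorem, the curve $G=0$ is smooth except for nodes at $b_\pm$, and $R=0$ meets it transversally at smooth points.

Let $w$ be a coordinate on $\PP^1$, and set
\begin{gather}
h=(w-1)^4+\delta,\qquad q_s=(w^2+s)\big((w+1)^2+\delta\big),\\
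F_s=G\,h+\varepsilon R\,q_s .
\end{gather}
We first choose $\delta>0$ small and then $\varepsilon>0$ small. On $V=B\times\PP^1$, the polynomial $F_s$ is a section of $\mathcal O(2,4)=-2K_V$. It defines a Calabi-Yau double cover
\begin{equation}
\varpi:\ Y_s=\{y^2+F_s=0\}\longrightarrow V .
\end{equation}

The branch divisor is the fibre product of two maps to $\PP^1$. One is the pencil $\{G+\lambda R=0\}\to\PP^1_\lambda$, whose total space is smooth. The other is $\lambda=\varepsilon q_s/h$. The divisor is singular only where both maps are critical.

The poles of $q_s/h$ are simple, so its critical values are bounded uniformly for $s\in[0,2]$ and for complex $s$ near zero. For small $\varepsilon$, the only possible common critical value is thus $\lambda=0$. This occurs only when $q_s$ has a multiple root, that is, for $s=0$. Hence $Y_s$ is smooth for $s\neq0$ in this range. The singularities of $Y_0$ are two ordinary double points $p_\pm$ over $(b_\pm,w=0)$.

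For $s\ne0$ the branch divisor is a smooth ample surface in both $V$ and $Y_s$. The Lefschetz theorem then gives $\pi_1(Y_s)=\pi_1(V)=1$.

Let $\omega_s$ be the Ricci-flat K\"ahler form in $2\pi\varpi^*c_1(\mathcal O(1,1))$. In the chart $u_0=1$, the normalized holomorphic volume form $\Omega_s$ is a positive multiple of
\begin{equation}
\Omega'_s=\frac{du_2\wedge du_3\wedge dw}{u_1u_4\,y}.
\end{equation}
Let $\sigma_0$ be complex conjugation of all coordinates, let $\iota$ change the signs of $u_3$ and $u_4$, and put $\sigma_1=\iota\sigma_0$. These are commuting involutions of $Y_s$ for real $s$, and $\iota$ exchanges $p_+$ and $p_-$. By inspection, and by uniqueness of the Ricci-flat metric,
\begin{equation}\label{real}
\sigma_i^*\omega_s=-\omega_s,\qquad \sigma_i^*\Omega_s=\overline\Omega_s .
\end{equation}

For $s>0$, $F_s$ is positive at all real points of $V$. Thus \emph{$\sigma_0$ acts freely on $Y_s$}.

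A fixed point of $\sigma_1$ on $B$ can be written with $u_0,u_1,u_2$ real and $u_3,u_4$ imaginary. An example is $[0:1:0:i:i\sqrt2]$. The equations force $u_3\neq0$. With $u_3=i$ they give $u_1^2+2u_2^2\le3$ and $u_0^2\le2$, so that
\[
G\le 10c_1+\tfrac32c_2-1<0 .
\]
For small $\varepsilon$ we therefore have $F_s<0$ on $\Lambda=B^{\sigma_1}\times\RP^1$. The fixed locus $L_s$ of $\sigma_1$ in $Y_s$ is an unbranched double cover of $\Lambda$.

\begin{lemma}\label{harm}
If $\varepsilon$ is small, then $L_s$ carries a nowhere vanishing harmonic 1-form $\nu_s$ for every $s\in(0,2]$, depending smoothly on $s$.
\end{lemma}

The proof is in appendix A. The first analytic construction of such forms on real loci of Calabi-Yau threefolds is due to Chiu, Platt and Spicer \cite{CPS}, who used collapsing K3 fibrations. We use a non-collapsing limit, because we need uniformity as $s\to0$.

\subsection{The period of the vanishing cycle}

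We represent the vanishing cycle of $p_+$ by two-spheres fibred over a path joining two zeros of $q_s$, as in \cite{KLMVW}. By the holomorphic Morse lemma there are coordinates near $b_+$ in which
\[
G/R=z_1^2+z_2^2,\qquad \frac{du_2\wedge du_3}{u_1u_4\sqrt R}=f(z_1,z_2)\,dz_1\wedge dz_2,\qquad f(0)\ne0 .
\]
Near the segment $w\in i[-\sqrt2,\sqrt2]$, put $y=\sqrt{Rh}\,z_3$. The equation of $Y_s$ and the volume form become
\begin{equation}
z_1^2+z_2^2+z_3^2=-\frac{\varepsilon q_s}{h},\qquad \Omega'_s=f\,\frac{dz_1\wedge dz_2}{z_3}\wedge\frac{dw}{\sqrt h}.
\end{equation}
For $(n,v)$ in the unit sphere of $\R^3\times\R$, set
\begin{equation}
w=i\sqrt s\,v,\qquad z=i\sqrt{\varepsilon s}\,\Big(\frac{(w+1)^2+\delta}{h(w)}\Big)^{1/2}n .
\end{equation}
This defines a continuous family of three-spheres $\Gamma_s\subset Y_s$, $s\in(0,2]$, which shrinks to $p_+$ as $s\to0$.

The integral of $dn_1\wedge dn_2/n_3$ over a two-sphere of radius $\sqrt{1-v^2}$ is $4\pi\sqrt{1-v^2}$. Hence, uniformly in $s$,
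\begin{equation}\label{period}
\int_{\Gamma_s}\Omega'_s=\pm4\pi f(0)\sqrt\varepsilon\,s\left(\int_{-1}^1\sqrt{1-v^2}\,\frac{\sqrt{(w+1)^2+\delta}}{h(w)}\,dv+O(\sqrt\varepsilon)\right),
\end{equation}
where the sign is independent of $s$. As $\delta\to0$, the integral in brackets converges uniformly to
\begin{equation}\label{I}
I(s)=\int_{-1}^1\sqrt{1-v^2}\,\frac{1+w}{(1-w)^4}\,dv=\frac{\pi\,(1-s)}{2\,(1+s)^{5/2}} .
\end{equation}
To obtain the last equality, use
\[
\Psi(r)=\int_{-1}^1\frac{\sqrt{1-v^2}}{r-w}\,dv=\frac\pi s\big(\sqrt{r^2+s}-r\big),\qquad I=-\tfrac13\Psi'''(1)-\tfrac12\Psi''(1).
\]
Now $I(s)\ge I(\frac12)>0$ for $s\le\frac12$, whereas $I(2)<0$. We can therefore fix $\delta$ and $\varepsilon$, once and for all, so that Lemma \ref{harm} holds and
\begin{equation}\label{sign}
\re\left(\int_{\Gamma_2}\Omega_2\Big/\int_{\Gamma_s}\Omega_s\right)<0\qquad\text{for all } s\in(0,\tfrac12].
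\end{equation}

\subsection{Special Lagrangian cycles of least mass}

Let $U_+$ be a small $\sigma_0$-invariant Milnor ball about $p_+$ in the total space of the family, disjoint from $U_-=\iota U_+$. Then $H_3(U_\pm\cap Y_s,\Z)=\Z$ for small $s\neq0$. Special Lagrangian vanishing spheres were obtained by Hein and Sun \cite[Appendix A]{HS}. We need to know that they have no competitors anywhere in $Y_s$.

\begin{lemma}\label{small}
For all small $s>0$ there is an embedded special Lagrangian three-sphere $S_+\subset U_+\cap Y_s$ with the following property. Up to orientation, $S_+$ and $S_-=\iota S_+$ are the only nonzero special Lagrangian integral cycles in $Y_s$, of any phase, whose mass is at most $\Vol(S_+)$.
\end{lemma}

The proof uses the following description of the metrics $g_s$ at small scales, which is derived in appendix B.

\begin{lemma}\label{bubble}
Let $s_j\to0$ and $r_j\to0$. Every pointed Gromov-Hausdorff limit of $(Y_{s_j},r_j^{-2}g_{s_j})$ is flat $\C^3$, the conifold, or $T^*S^3$ with a Stenzel metric.
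\end{lemma}

Recall that convergence to a smooth limit is smooth. Recall also that the conifold has one singular point, and that its volume density there and the asymptotic volume ratio of the Stenzel metric both equal $16/27$.

\begin{proof}[Proof of Lemma \ref{small}]
It suffices to prove the statement along a subsequence of an arbitrary sequence $s_j\to0$, and we pass to subsequences freely. Let $\rho_j^{-2}$ be the maximum norm of the curvature of $Y_{s_j}$, attained at $x_j^+$. The metrics converge smoothly away from the nodes and their limit is singular (see appendix B). So $\rho_j\to0$, and after applying $\iota$ we may assume that $x_j^+\to p_+$. Put $x_j^-=\iota x_j^+$.

All limits at scale $\rho_j$ are smooth. The one based at $x_j^+$ is not flat, so it is a Stenzel space. Its zero section is special Lagrangian, with $H^1(S^3)=H^2(S^3)=0$. McLean's implicit function argument \cite{McL} deforms it to a special Lagrangian sphere $S_{+,j}\subset U_+\cap Y_{s_j}$, whose phase is that of its period. This sphere is unique in a fixed $C^{1,\gamma}$ neighbourhood of the zero section, and its volume is of order $\rho_j^3$.

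Let $T_j$ be a nonzero special Lagrangian cycle of mass at most $\Vol(S_{+,j})$. We claim that its support lies within distance $O(\rho_j)$ of $\{x_j^+,x_j^-\}$. Otherwise there are points $z_j$ of the support with $d(z_j,x_j^\pm)/\rho_j\to\infty$. Consider the limit at scale $\rho_j$ based at $z_j$.

This limit cannot be flat. If it were, the $T_j$ would converge to a nonzero calibrated cycle of finite mass in $\C^3$, contradicting the monotonicity formula.

So it is a Stenzel space, and $z_j$ tends to a node, say $p_+$. Now rescale by $d_j=d(z_j,x_j^+)$, which satisfies $d_j\to0$ and $d_j/\rho_j\to\infty$. The points $z_j$ and $x_j^+$ have distinct limits. By Bishop-Gromov comparison with the two Stenzel regions, both limit points have density at most $16/27$. The limit space thus has two singular points, which contradicts Lemma \ref{bubble}. This proves the claim.

It follows that $T_j$ is a sum of two cycles, one near each of $x_j^\pm$. After rescaling, a nonzero summand converges to a nonzero compactly supported calibrated cycle in the Stenzel space. The squared distance to the zero section is strictly convex away from the zero section \cite{TW}. The first variation formula, applied to its gradient, shows that the limit is supported on the zero section. By the constancy theorem it is an integer multiple of the zero section.

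The mass bound leaves room for only one nonzero summand, with multiplicity one. Allard's theorem and local uniqueness now give $T_j=\pm S_{+,j}$ or $T_j=\pm\iota S_{+,j}$ for large $j$.
\end{proof}

Fix $s_0\in(0,\frac12]$ so small that Lemma \ref{small} applies and $\Gamma_{s_0}\subset U_+$. Uniqueness implies that $\sigma_0$ preserves each of $S_\pm$. A free involution of $S^3$ preserves orientation and has quotient $\RP^3$ \cite{Liv}. By (\ref{real}), the period of $S_+$ is then real. We orient $S_\pm$ so that they are calibrated by $\re\Omega_{s_0}$.

The classes of $S_+$ and $\Gamma_{s_0}$ in $H_3(U_+\cap Y_{s_0},\Z)=\Z$ have nonzero periods, so they are rational multiples of each other. Identify all the $Y_s$, $s\in[s_0,2]$, with $Y=Y_{s_0}$ by a smooth trivialization that commutes with $\sigma_0$ and $\sigma_1$. Then (\ref{sign}) gives
\begin{equation}\label{neg}
\int_{S_+}\re\Omega_{s_0}>0,\qquad \int_{S_+}\re\Omega_2<0 .
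\end{equation}

\section{Topological membranes}

\subsection{Choice of target space}

Let $M$ be the quotient of $Y\times\R$ by $(p,\theta)\mapsto(\iota p,\theta+1)$. It carries the torsion-free $G_2$ structures
\begin{equation}
\Phi^0_s=d\theta\wedge\omega_s+\re\Omega_s .
\end{equation}
By (\ref{real}), they are preserved by the involution $\tau(p,\theta)=(\sigma_0p,-\theta)$. Since $\sigma_0$ is free, the fixed locus of $\tau$ is $L_s\times\{\frac12\}$.

The space $M/\tau$ is the quotient of the simply connected manifold $Y\times\R$ by the infinite dihedral group generated by $(\sigma_0,-\theta)$ and $(\sigma_1,1-\theta)$. Its fundamental group is obtained by killing the elements with fixed points \cite{Arm}. These are the conjugates of the second generator, so $\pi_1(M/\tau)=\Z_2$.

We use the following result of Joyce and Karigiannis \cite[Theorem 1.1]{JK}. Suppose that an involution $\tau$ preserves a torsion-free $G_2$ structure on a compact manifold $M$, and that its fixed locus is nonempty and carries a nowhere vanishing harmonic 1-form. Then $M/\tau$ has a resolution $X$ with $\pi_1(X)=\pi_1(M/\tau)$. For all small values $\ell>0$ of a gluing parameter, $X$ has a torsion-free $G_2$ structure. As $\ell\to0$, this structure converges to the original one in $C^0$ away from the exceptional set. Its holonomy is exactly $G_2$ if $\pi_1(X)$ is finite.

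By Lemma \ref{harm} this applies for each $s\in[s_0,2]$, and gives structures $\Phi_s^\ell$. One range of $\ell$ works for all these $s$, and $\Phi_s^\ell$ can be taken continuous in $s$. To see this, consider the two steps of the construction.

The first step produces a closed $G_2$ structure with small torsion. Its ingredients are a tubular neighbourhood of the fixed locus, a connection on the normal bundle, and correction forms obtained fibre by fibre over the fixed locus. These can be chosen smoothly in $s$, which enters as one more base parameter. The constants in the estimates depend on bounds for these data and on a lower bound for $|\nu_s|$, so they are uniform on $[s_0,2]$.

The second step is Joyce's existence theorem \cite[Theorem 2.7]{JK}, whose threshold for $\ell$ depends only on those constants. Its solution is a uniform limit of iterates that are continuous in $s$. This parameter dependence is treated in \cite[section 6]{CGH}.

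We identify the resulting manifolds with a fixed $X$, using the identity on a neighbourhood of the closure of
\begin{equation}
N=\big(Y\times(-\tfrac14,\tfrac14)\big)/\tau .
\end{equation}
This region is disjoint from the exceptional set. The path in the theorem will be $\Phi_s=\Phi^\ell_s$ for a small fixed $\ell$.

\subsection{The instanton and its topological term}

The region $N$ contains the hypersurface $W=\{\theta=0\}=Y/\sigma_0$. This in turn contains
\begin{equation}
P_\pm=S_\pm/\sigma_0\cong\RP^3 ,
\end{equation}
both of which are associative for $\Phi^0_{s_0}$. We put
\[
\alpha=[P_+]\in H_3(X,\Z),\qquad m=\Vol(P_+)=\tfrac12\Vol(S_+).
\]

The cycles $P_\pm$ are rigid. Indeed, normal fields along $S_\pm\times\{0\}$ are pairs $(f,\eta)$ of a function and a 1-form. Up to signs, McLean's operator is $(f,\eta)\mapsto(d^*\eta,\,df+*d\eta)$. Since $b_1(S^3)=0$, its kernel is spanned by $\partial_\theta$. This field is odd under $\tau$ and does not descend to $P_\pm$. So $D$ is injective on $P_\pm$, and it is invertible by self-adjointness.

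As $\ell\to0$, the topological term in the sector $\alpha$ satisfies
\begin{equation}
[\Phi_s^\ell]\cdot\alpha=\int_{P_+}\Phi^\ell_s\ \longrightarrow\ \frac12\int_{S_+}\re\Omega_s .
\end{equation}
By (\ref{neg}), for small $\ell$ it is positive at $s_0$ and negative at $s=2$. In particular $\alpha\neq0$, and the topological term vanishes at some $s_1\in(s_0,2)$. An associative cycle in the class $\alpha$ would have positive mass equal to $[\Phi^\ell_s]\cdot\alpha$. This proves part (ii) of the theorem.

\subsection{A $\Z_2$ charge}

To prove part (i) we must separate $P_+$ from $P_-$. We must also exclude cycles that lie near the exceptional set. Both are achieved by a class $c\in H^3(X,\Z_2)$ with
\begin{equation}\label{charge}
c(P_+)=1,\qquad c(P_-)=0,\qquad c|_{X\setminus W}=0 .
\end{equation}

Let $e$ be the generator of the $\sigma_0$-equivariant cohomology ring $\Z_2[e]$ of a point. Let $\beta\in H^2_{\sigma_0}(B,\Z_2)$ be the equivariant Poincar\'e dual of the sphere $B_+$. Its restriction to $b_-$ is zero. Its restriction to $b_+$ is the equivariant Euler class of the normal plane to $B_+$. This is $e^2$, because $\sigma_0$ acts on that plane as $-1$.

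Pull $\beta$ back along $Y\to B$ to $H^2_{\sigma_0}(Y,\Z_2)=H^2(W,\Z_2)$. The sphere $S_\pm$ maps into a small invariant ball about $b_\pm$, which retracts equivariantly to its centre. Hence $\beta|_{P_+}=e^2$ and $\beta|_{P_-}=0$.

Let $c$ be the product of $\beta$ with the mod 2 Thom class of $W$ in $X$, extended by zero. The normal bundle of $W$ has first Stiefel-Whitney class $e$, so $c|_W=e\beta$. On $P_+=\RP^3$ the class $e$ generates $H^1$, and $e^3[\RP^3]=1$. This proves (\ref{charge}).

\subsection{The zero locus}

We now set $s=s_0$. It suffices to prove part (i) along a subsequence of an arbitrary sequence $\ell_j\to0$. Write $\Phi^j=\Phi^{\ell_j}_{s_0}$ and $\Phi^0=\Phi^0_{s_0}$.

We may assume that $\Phi^j\to\Phi^0$ smoothly on $N$. Indeed, the metrics are Ricci-flat and converge in $C^0$ near $\overline N$. By Anderson's regularity theorem \cite{And}, they converge smoothly after pullback by embeddings of $\overline N$. These embeddings can be chosen uniformly Lipschitz and uniformly convergent to the inclusion. The pulled back 3-forms are parallel, so they subconverge smoothly. They converge weakly to $\Phi^0$, by weak continuity of Jacobian minors, so their limit is $\Phi^0$. The embeddings are homotopic to the inclusion, and we suppress them from the notation.

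By rigidity and the implicit function theorem, $P_\pm$ deform to rigid $\Phi^j$-associatives $P_{\pm,j}$. Each is unique in a fixed $C^{1,\gamma}$ neighbourhood of $P_\pm$. Let $T_j$ be any $\Phi^j$-associative cycle in the class $\alpha$. Its mass is
\begin{equation}\label{mass}
\mathbf M(T_j)=[\Phi^j]\cdot\alpha=\Vol(P_{+,j})\ \longrightarrow\ m .
\end{equation}
We must show that $T_j=P_{+,j}$ for large $j$.

Restrict $T_j$ to $N$ and lift it to $Y\times(-\frac14,\frac14)$. A subsequence converges to a $\Phi^0$-associative current $T$, which has no boundary in this open set and has mass at most $2m$. Since $c(\alpha)=1$, (\ref{charge}) shows that every $T_j$ meets $W$. Hence the support of $T$ meets $\{\theta=0\}$.

Next we show that $T$ is horizontal. Let $\chi\geq0$ be an even smooth function with compact support in $(-\frac14,\frac14)$. The form $\chi(\theta)\,d\theta\wedge\omega_{s_0}$ is closed and $\tau$-invariant, so it extends by zero to a closed form on $X$. It vanishes on $P_+$, and hence it pairs to zero with $T_j$. In the limit,
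\begin{equation}\label{hor}
T(\chi\,d\theta\wedge\omega_{s_0})=0 .
\end{equation}
Now $\omega_{s_0}=\Phi^0(\partial_\theta,\cdot,\cdot)$. An oriented orthonormal basis of an associative plane satisfies $e_2\times e_3=e_1$ and its cyclic permutations, so
\begin{equation}
(d\theta\wedge\omega_{s_0})(e_1,e_2,e_3)=\sum_{\rm cyclic}d\theta(e_1)\,\langle\partial_\theta,e_2\times e_3\rangle=\sum_{i}d\theta(e_i)^2 .
\end{equation}
Equation (\ref{hor}) therefore forces $d\theta$ to vanish on almost every tangent plane of $T$. These planes are then special Lagrangian planes in $TY$.

It follows that multiplying $T$ by a function of $\theta$ creates no boundary. Approximating step functions, we see that the restriction $T^a$ of $T$ to $\{|\theta|\le a\}$ is an integral cycle for each $a\in[0,\frac14)$. Its projection to $Y$ is a special Lagrangian cycle of the same mass.

For $a>0$ the cycle $T^a$ is nonzero, so Lemma \ref{small} gives $\mathbf M(T^a)\ge2m$. Letting $a\to0$ gives $\mathbf M(T^0)\ge2m\ge\mathbf M(T)$. Thus $T=T^0$, and a second application of Lemma \ref{small} gives
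\begin{equation}
T=S_+\times\{0\}\qquad\text{or}\qquad T=S_-\times\{0\}.
\end{equation}

By Allard's theorem and local uniqueness, for large $j$ we have
\[
T_j=P_{\pm,j}+T'_j ,
\]
where $T_j'$ is an associative cycle, possibly zero, supported outside $\{|\theta|<\frac18\}$. By (\ref{charge}) we have $c(T_j')=0$. Since $c(T_j)=1$, the sign must be $+$. Then (\ref{mass}) gives $\mathbf M(T'_j)=0$, so $T_j=P_{+,j}$. This proves part (i) and completes the proof of the theorem. \qed

\subsection{Observables}

We can now evaluate (\ref{Z}). For $\Phi_{s_0}$, an immersed zero of $\Xi$ in the class $\alpha$ defines an associative cycle, which must be $P$. The immersion is then a covering of $P$ of degree one. For $\Phi_{s_1}$, an immersed zero of either orientation would have zero volume, so there is none.

\begin{corollary}
Summed over all worldvolume topologies, the localized partition function in the sector $\alpha$ is
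\begin{equation}
\mathcal Z_\alpha(\Phi_{s_0})=\pm\,e^{-t\,\Vol(P)},\qquad \mathcal Z_\alpha(\Phi_{s_1})=0 .
\end{equation}
In particular $n_\alpha$ is not a deformation invariant, even modulo two.
\end{corollary}

Inserting a descendant $\mathcal O^{(3)}_a=-\int x^*a$ of \cite{AMS}, for a closed 3-form $a$, multiplies both expressions by $-[a]\cdot\alpha$. So the correlators of these operators jump as well. Adding singular or multiply wrapped associatives to the moduli space changes nothing, because the class contains none at either parameter value.

Joyce \cite{J} considers a different class of deformations. Associatives are defined by a closed positive 4-form $\psi$. This form is \emph{tamed} by a closed positive 3-form if the latter is positive on all $\psi$-associative planes. One varies $\psi$ and keeps the cohomology class of the taming form fixed. Joyce predicted that counts of associatives fail to be invariant even under these deformations. The theorem implies this without any assumption about the possible singularities.

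\begin{corollary}
Let $n$ be a function on a dense set of tamed 4-forms on $X$. Suppose that $n(\psi)=0$ whenever $\alpha$ contains no $\psi$-associative cycle. Suppose also that $n(\psi)\ne0$ whenever the only such cycle is a rigid embedded $\RP^3$. Then there is a path of 4-forms, all tamed by one fixed closed 3-form, whose endpoints have different values of $n$.
\end{corollary}

\begin{proof}
Taming is an open condition, so $*\Phi_s$ has a convex neighbourhood $\mathcal U_s$ of closed 4-forms tamed by $\Phi_s$. Since $[\Phi_2]\cdot\alpha<0$, we have $n=0$ on $\mathcal U_2$.

Next let $\psi_j\to*\Phi_{s_0}$, and let $T_j$ be $\psi_j$-associative cycles in the class $\alpha$. They are calibrated pointwise by 3-forms which converge smoothly to $\Phi_{s_0}$ but need not be closed. Their masses therefore tend to $\Vol(P)$, and their generalized mean curvatures tend uniformly to zero. By part (i) they converge to $P$. By Allard's theorem and rigidity, $T_j$ is eventually the unique small deformation of $P$. After shrinking $\mathcal U_{s_0}$, we thus have $n\ne0$ there.

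Finitely many successively overlapping sets $\mathcal U_s$ join $\mathcal U_{s_0}$ to $\mathcal U_2$, and each overlap meets the domain of $n$. So $n$ is not constant on one of them.
\end{proof}

The last consequence identifies the step at which the formal argument for invariance fails.

\begin{corollary}
There is a sequence of embedded $\Phi_{s_j}$-associative copies of $\RP^3$ in the class $\alpha$, with $s_j\to s_*\in[s_0,2]$, which converges as currents to a $\Phi_{s_*}$-associative cycle that is singular or has multiplicity greater than one.
\end{corollary}

\begin{proof}
The space of pairs $(s,Q)$, with $Q$ an embedded $\Phi_s$-associative $\RP^3$ in the class $\alpha$, is the zero set of a family of Fredholm sections of index zero. If it were compact, the mod 2 degrees at $s_0$ and at $2$ would agree. They are $1$ and $0$. So some sequence in this space has no smoothly convergent subsequence. The masses are bounded, so a subsequence converges to an associative cycle. By Allard's theorem the limit is not an embedded submanifold of multiplicity one.
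\end{proof}

\section{Concluding remarks}

\subsection{Membrane instanton expansion}

The instanton expansion proposed in \cite{AMS} was modelled on the A-model, whose coefficients are constant on moduli space. Our example rules out constant coefficients for the individual sectors, whenever a rigid $\RP^3$ has nonzero weight. This covers the weight $|H_1(\Sigma_3,\Z)|=2$ used in \cite{HM,J}. If the coefficient at $s_0$ were continued unchanged to $s=2$, it would multiply a factor $e^{-t[\Phi]\cdot\alpha}$ that grows with $t$.

This does not contradict Joyce's conjecture that the full superpotential is invariant up to a change of coordinates. It shows that, if the conjecture holds, the coefficients cannot be treated one sector at a time. For D-brane instantons, a compensation by multi-instanton effects is described in \cite{GU}.

\subsection{Additional open questions}

We have not located the walls or identified the degenerate cycles. It is natural to expect that $P$ breaks into intersecting pieces, as in the connected sum transition of \cite{J,B1}, but we have not proved this.

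Our sectors are integral homology classes. The chain $S_+\times[0,1]$ shows that $[P_+]-[P_-]$ is annihilated by two, and (\ref{charge}) shows that it is nonzero. In a sum over torsion classes the relative sign of $P_+$ and $P_-$ would matter, and a discrete theta angle $(-1)^c$ reverses it. It would be interesting to relate this choice to the flat $C$-fields of M-theory on $X$, and to find a simply connected example.

\appendix

\section{Harmonic forms on the real locus}

We prove Lemma \ref{harm}. The metric estimates are of a standard kind; compare \cite{RuZ}. Let $\omega_V$ be a product K\"ahler form in $2\pi c_1(\mathcal O(1,1))$. Consider a smooth double cover $y^2+F=0$. Its Ricci-flat form is invariant under $y\mapsto-y$, so it is the pullback of $\omega_F=\omega_V+i\partial\bar\partial\phi_F$. Here $\phi_F$ is continuous on $V$ and
\begin{equation}\label{MA}
\omega_F^3=a_F\,|F|^{-1}\omega_V^3,\qquad \sup\phi_F=0 .
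\end{equation}
The norm on $-2K_V$ is induced by $\omega_V$, and $a_F$ normalizes the total volume.

Let $F\to F_*=Gh$. The divisor of $F_*$ is reduced with normal crossings, so $|F_*|^{-1}\in L^p$ for all $p<2$. By the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}, $|F|^{-1}\to|F_*|^{-1}$ in $L^{3/2}$. Thus $a_F$ converges, and Ko\l odziej's estimate \cite{Kol} bounds $\phi_F$ uniformly.

On the double cover put $E=\mathrm{tr}_{\omega_F}\varpi^*\omega_V$. The Chern-Lu inequality gives $\Delta\log E\ge-CE$, where $C$ depends only on $\omega_V$. Also $\Delta\phi_F=3-E$. Hence
\begin{equation}
\Delta\big(\log E-(C+1)\phi_F\big)\ge E-3(C+1),
\end{equation}
and the maximum principle bounds $E$ uniformly. Together with (\ref{MA}), this makes $\omega_F$ uniformly equivalent to $\omega_V$ on compact subsets of $\{F_*\ne0\}$. The Evans-Krylov and Schauder estimates bound all derivatives there.

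Any limit of $\phi_F$ extends to a bounded $\omega_V$-plurisubharmonic solution of (\ref{MA}) for $F_*$. Such a solution is unique up to a constant \cite{Bl}. Since $|F_*|^{-1}=|G|^{-1}|h|^{-1}$, one solution is the sum of the bounded solutions of the corresponding equations on $B$ and on $\PP^1$, which exist by \cite{Kol}. So $\omega_F$ converges smoothly on $\{F_*\neq0\}$ to a product metric.

The compact manifold $\Lambda=B^{\sigma_1}\times\RP^1$ lies in $\{F_*\ne0\}$. In the limiting metric it is a Riemannian product, and the arclength form of $\RP^1$ is parallel and nonzero. Harmonic representatives depend smoothly on the metric. The harmonic representative of the class of this form is therefore nowhere zero for all $F$ close to $F_*$. Finally, $F_s\to F_*$ uniformly in $s\in(0,2]$ as $\varepsilon\to0$, and $L_s\to\Lambda$ is a Riemannian covering. Pulling back gives $\nu_s$. \qed

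\section{Rescaled limits near the conifold point}

We prove Lemma \ref{bubble}, using the structure theory of non-collapsed limits \cite{CC,CCT,DS}. As $s\to0$, the metrics $g_s$ converge to the singular Ricci-flat metric on $Y_0$. The convergence is smooth away from the nodes and holds globally in the Gromov-Hausdorff sense, with limit homeomorphic to $Y_0$ \cite{RoZ,DS}. The tangent cone at each node is the conifold \cite[Theorem 1.4]{HS}. Every point of $Y_0$ thus has volume density at least $16/27$.

Let $Y_\infty$ be a rescaled limit. By volume convergence and Bishop-Gromov comparison, every ball in $Y_\infty$ has at least $16/27$ of the Euclidean volume. The same holds in any tangent cone $\mathcal C$ of $Y_\infty$, taken at a point or at infinity. A singularity of $\mathcal C$ away from its vertex would give an iterated tangent cone $\C\times\C^2/\Gamma$ with $\Gamma$ nontrivial, whose density is at most $\frac12$. Hence $\mathcal C$ is a Ricci-flat K\"ahler cone with smooth link.

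The vertex of such a cone is a klt singularity whose normalized volume is $27$ times its density \cite{HS,LiX}. Liu and Xu \cite[Theorem 1.3]{LX} proved that a non-smooth klt threefold singularity has normalized volume at most $16$, with equality only for the ordinary double point. So either $\mathcal C$ is flat, or its vertex is an ordinary double point. In the latter case the Reeb field is the standard one, by uniqueness of the volume-minimizing valuation \cite{LiX}. The cone metric is then unique up to automorphisms \cite{NS}, and $\mathcal C$ is the conifold.

If a tangent cone at infinity is flat, then $Y_\infty$ is flat. Otherwise its asymptotic volume ratio is $16/27$. If $Y_\infty$ then has a singular point, the volume ratio about that point is constant. So $Y_\infty$ is a cone, and it is the conifold.

There remains the case in which $Y_\infty$ is smooth and all its tangent cones at infinity are the conifold. It then has quadratic curvature decay, and it converges to the conifold at a polynomial rate \cite[Theorem 1.2]{SZ}. By Conlon and Hein \cite[Theorem C]{CH}, it is a Stenzel space or the resolved conifold. The exceptional curve of the latter would give 2-cycles in $Y_{s_j}$ on which $\omega_{s_j}$ has positive periods of order $r_j^2\to0$. This is impossible, because all periods lie in $2\pi\Z$. \qed

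\end{document}
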